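\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lessapprox}
\newcommand{\ga}{\gtrapprox}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title{Hausdorff dimension of general intersections in the full range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\ge2$ and let $A,B\subset\R^n$ be measurable sets with positive and finite $s$- and $t$-dimensional Hausdorff measures. We prove that if $s+t>n$, then for almost every orthogonal map $g$ we have $\dim A\cap(g(B)+z)\ge s+t-n$ for a set of $z$ of positive Lebesgue measure. This range is optimal and confirms a conjecture of Mattila. The exceptional maps form a set of less than full dimension. The result follows from an $L^p$ estimate for the projections $(x,y)\mapsto x-g(y)$, which we derive from the Kakeya estimate of Wang and Zahl and Bourgain's projection theorem.
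\end{abstract}
\maketitle

\section{Introduction}

Let $n\ge2$ and $N=n(n-1)/2=\dim O(n)$. For $g\in O(n)$ define $P_g:\R^n\times\R^n\to\R^n$ by $P_g(x,y)=x-g(y)$. The level set $P_g^{-1}\{z\}\cap(A\times B)$ is a similar copy of $A\cap(g(B)+z)$, so intersections can be studied through these projections. We prove two theorems, whose notation is explained in Section \ref{prel}.

\begin{thm}\label{inter}
Let $s,t>0$ with $s+t>n$. There is $\e>0$, depending only on $n$ and $s+t$, with the following property. Let $A\subset\R^n$ be $\mathcal H^s$ measurable and $B\subset\R^n$ be $\mathcal H^t$ measurable, with $0<\mathcal H^s(A)<\infty$ and $0<\mathcal H^t(B)<\infty$. Then there is a Borel set $E\subset O(n)$ with $\dim E\le N-\e$ such that for every $g\in O(n)\setminus E$,
\begin{equation}\label{i1}
\dim A\cap(g(B-y)+x)\ge s+t-n
\end{equation}
for $\mathcal H^s\times\mathcal H^t$ almost all $(x,y)\in A\times B$, and
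\begin{equation}\label{i2}
\mathcal L^n(\{z\in\R^n:\dim A\cap(g(B)+z)\ge s+t-n\})>0.
\end{equation}
In particular, this holds for $\theta_n$ almost all $g$.
\end{thm}

\begin{thm}\label{proj}
For every $\gamma>0$ there are $p>1$, $\e>0$ and $C<\infty$ with the following property. Suppose that $\lambda\in\mathcal M([0,1]^{2n})$ satisfies
\begin{equation}\label{wolff}
\lambda(\{U\in B(U_0,R):|P_hU-z|\le a\})\le a^{1+\gamma}R^{n-1}
\end{equation}
for all $U_0\in\R^{2n}$, $h\in O(n)$, $z\in\R^n$ and $0<a\le R\le1$. Let $\theta\in\mathcal M(O(n))$ satisfy $\theta(B(g,r))\le r^{N-\e}$ for all $g$ and $r>0$. Then $P_{g\sharp}\lambda\ll\mathcal L^n$ for $\theta$ almost all $g$, and
\begin{equation}\label{Lp}
\iint P_{g\sharp}\lambda(z)^p\,dz\,d\theta g\le C\lambda(\R^{2n}).
\end{equation}
\end{thm}

Mattila proved the almost everywhere conclusion of Theorem \ref{inter} when $s+t>n$ and $s>(n+1)/2$ in \cite{M85}, and when $s+(n-1)t/n>n$ in \cite[Theorem 1.3]{M24}. The latter proof is an $L^2$ argument based on the spherical average estimates of Wolff and of Du and Zhang. He conjectured in \cite{M24} that $s+t>n$ is enough; see also the survey \cite{M23}.

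Recently Pham, Shen and Tran \cite{PST} made progress in the plane. From the Kakeya estimate of Wang and Zahl \cite{WZ} they deduced that $\dim(A-g(B))\ge\min\{\dim A+\dim B,2\}$ for almost all $g$. As they point out, that argument does not give positive area. By a different method they obtained positive area when both dimensions exceed $(\sqrt{13}-1)/2=1.302\ldots$. Thus for $s=t$ the known thresholds for positive measure were $1.302\ldots$ for $n=2$ and $n^2/(2n-1)$ for $n\ge3$. Theorem \ref{inter} lowers them to $n/2$.

The condition $s+t>n$ cannot be weakened to $s+t\ge n$. Let $A$ be purely $1$-unrectifiable with $0<\mathcal H^1(A)<\infty$ and let $B$ be a ball in a hyperplane. By the Besicovitch--Federer theorem, $\mathcal L^n(A-g(B))=0$ for almost all $g$.

The main step towards Theorem \ref{proj} is Theorem \ref{lines}. Roughly, it says that a rapidly oscillating function on $\R^3$ cannot have large means along a family of lines with many lines through each point, unless the lines lie in planes. Section \ref{projections} lifts this to all dimensions, one dimension at a time, and Section \ref{intersections} deduces Theorem \ref{inter}.

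Several ideas are borrowed. The passage from plane rotations to lines goes back to Elekes and Sharir \cite{ES}. Its combination with \cite{WZ}, and the planar case of \eqref{prodbound}, appear in \cite{PST}. Lemma \ref{planks} is the factoring procedure of \cite{WZ}. Our plane fields and slabs are versions of the planiness and graininess of Katz, \L aba and Tao \cite{KLT}, and analysing them with sum-product theory is in the spirit of the Katz--Tao program described in \cite{WZ}. The passage from an $L^p$ estimate to level sets follows \cite[Section 3]{M24}, where it is based on an argument of Harris.

\section{Preliminaries}\label{prel}

We write $\mathcal L^n$ for Lebesgue measure, $\mathcal H^s$ for Hausdorff measure, $\dim$ for Hausdorff dimension and $\theta_n$ for the Haar probability measure of $O(n)$. The set $\mathcal M(A)$ consists of the non-zero finite Borel measures with compact support in $A$. Push-forwards are denoted by $f_\sharp\mu$, and absolutely continuous measures are identified with their densities. The symbols $\lesssim$ and $\sim$ allow constant factors.

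We use two deep theorems. A $\delta$-tube is the $\delta$-neighbourhood of a unit segment. Tubes are essentially distinct if no two share more than half of their volume.

\begin{thm}[{\cite[Corollary 1.10]{WZ}}]\label{WZ}
For every $\e>0$ there is $K$ such that the following holds for small $\delta$. Let $\mathbb T$ be a set of essentially distinct $\delta$-tubes in the unit ball of $\R^3$ such that every convex set $W$ contains at most $M|W|\delta^{-2}$ of them. If $Y(T)\subset T$ and $|Y(T)|\ge\beta|T|$ for all $T\in\mathbb T$, then $|\bigcup Y(T)|\gtrsim\delta^\e\beta^KM^{-1}\delta^2\#\mathbb T$.
\end{thm}

\begin{thm}[{\cite{B}, in the form of \cite[Theorem 1]{He}}]\label{Bou}
For $0<a<2$ and $\kappa>0$ there is $\e>0$ such that the following holds for small $\delta$, where $N_\delta$ is the $\delta$-covering number. Let $E\subset B^2(0,1)$ satisfy $\delta^{-a+\e}\le N_\delta(E)\le\delta^{-a-\e}$, and let $\nu$ be a probability measure on the set of directions. Suppose that for $r\ge\delta$ every $r$-ball $D$ satisfies $N_\delta(E\cap D)\le\delta^{-\e}r^\kappa N_\delta(E)$, and every arc of length $r$ has $\nu$ measure at most $\delta^{-\e}r^\kappa$. Then for all directions outside a set of $\nu$ measure at most $\delta^\e$, the orthogonal projection $\pi$ satisfies $N_\delta(\pi E')\ge\delta^{-a/2-\e}$ whenever $E'\subset E$ and $N_\delta(E')\ge\delta^\e N_\delta(E)$.
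\end{thm}

\subsection*{Entropy conventions}
Theorem \ref{proj} will be proved by contradiction, so in Sections \ref{two}--\ref{projections} we have a sequence of scales $\delta\to0$. Measures, functions and random elements depend on $\delta$, while exponents do not. We pass to subsequences without mention. We write $M\la M'$ or $M=O^*(M')$ if $|M|\le\delta^{-o(1)}M'$, and $M\approx M'$ if $M\la M'\la M$. An event is \emph{large} if its probability is $\approx1$. A \emph{refinement} of a probability measure is a probability measure with density $\la1$ with respect to it, for example the conditional measure on a large event.

A \emph{variable} is a random element with $\delta^{-O(1)}$ values. It is \emph{uniform with entropy $H(Y)$} if it takes $\la\delta^{-H(Y)}$ values, each with probability $\la\delta^{H(Y)}$. By dyadic pigeonholing every variable is uniform in some refinement. It then stays uniform, \emph{with the same entropy}, in all further refinements. A diagonal argument handles countably many variables at once. We always refine so that the variables under discussion and their finite tuples are uniform. Then $H$ is the limit of Shannon entropy divided by $\log(1/\delta)$. So the usual identities and inequalities hold, with $H(Y|Y')=H(Y,Y')-H(Y')$.

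For a random vector $V=O^*(1)$, let $[V]_\rho$ be the dyadic cube of side $\sim\delta^\rho$ containing $V$. On compact manifolds we use charts. Uniformity for rational $\rho$ gives it for all $\rho$, and entropies are Lipschitz in $\rho$. In entropies and conditionings $V$ stands for $[V]_1$, unless $V$ has been declared a variable. We shall use the following standard facts constantly.

\begin{enumerate}
\item[(P1)] We say that $Y'$ \emph{determines} $Y$ if $H(Y|Y')=0$. Keeping the most likely value of $Y$ for each value of $Y'$, we can then refine so that $Y$ is a function of $Y'$.

\item[(P2)] We call $Y$ and $Y'$ \emph{independent given $Y''$} if $H(Y|Y',Y'')=H(Y|Y'')$. A variable determined both by $(Y,Y'')$ and by $(Y',Y'')$ is then determined by $Y''$. Also, after atypical values are discarded, the joint law is a refinement of the exactly conditionally independent one. So if a relation between $Y,Y',Y''$ holds on a large event, Fubini's theorem lets us replace $Y'$ by a function of $Y''$ so that it still holds on a large event.

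\item[(P3)] Fixing a typical value of $Y'$ gives a probability space with entropies $H(\,\cdot\,|Y')$. A result proved for all sequences applies to all typical values at once, since it applies to the worst of them.

\item[(P4)] A \emph{copy of $V$ over $Y$} is a new random element $V'$ which has the conditional law of $V$ given $Y$, and which is conditionally independent of everything introduced earlier. This independence, in the sense of (P2), survives refinement. The \emph{spread} of $V$ over $Y$ is the largest $\sigma\le1$ with $H([V]_\sigma|Y)=0$. If $\sigma<1$, then $|V-V'|\approx\delta^\sigma$ after a refinement.
\end{enumerate}

A \emph{growth point} of a continuous non-decreasing function $\varphi$ on $[0,1]$ is a $\sigma\in(0,1)$ such that $\varphi(\rho)>\varphi(\sigma)$ for all $\rho>\sigma$. If $\varphi(0)=0$ and $\varphi(\rho)\ge c\rho$ with $c>0$, there are arbitrarily small growth points.

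For a box $W\subset\R^3$ we define $\vol W$ by $|W|\approx\delta^{3-\vol W}$. This is the largest possible entropy of a random point of $W$.

\section{Two lemmas}\label{two}

Put $X^\perp=(X_2,-X_1)$. The field $\alpha(X)=\alpha^0+\beta X^\perp$ has the property that $\alpha\cdot(1,w)$ is constant along every line of slope $w$. The first lemma is a converse.

\begin{lem}\label{rigid}
Let $c>0$ and $0<\kappa\le1$. Let $X,\alpha\in\R^2$ and $w\in\R$ be random and $O^*(1)$, and put $b=X_2-wX_1$ and $m=\alpha\cdot(1,w)$. Suppose that
\begin{itemize}
\item $H(X)=2$ and $H([w]_\rho)\ge c\rho$ for $0\le\rho\le1$,
\item $w$ is independent of $(X,[\alpha]_\kappa)$,
\item $(w,b)$ determines $[m]_\kappa$.
\end{itemize}
Then there are non-random $\alpha^0\in\R^2$ and $\beta\in\R$ such that $\alpha=\alpha^0+\beta X^\perp+O^*(\delta^\kappa)$ on a large event.
\end{lem}

\begin{proof}
Let $\delta^{d(\rho)+o(1)}$ be the supremum over $\alpha^0,\beta$ of the probability that $|\alpha-\alpha^0-\beta X^\perp|\le\delta^\rho$. The function $d$ is non-decreasing and Lipschitz, and $d(0)=0$. Let $\rho_0$ be its last zero in $[0,\kappa]$, and suppose that $\rho_0<\kappa$.

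Refine so that $\alpha-\alpha^0-\beta X^\perp=O^*(\delta^{\rho_0})$. Here $\beta=O^*(1)$, because $H(X)=2$. Replace $\alpha$ by $\delta^{-\rho_0}(\alpha-\alpha^0-\beta X^\perp)$ and $\kappa$ by $\kappa-\rho_0$. The hypotheses persist, since $X^\perp\cdot(1,w)=b$. Now, in every refinement,
\begin{equation}\label{nonflat}
H([\alpha-\beta X^\perp]_\rho)>0\quad\text{for all $\rho>0$ and all non-random $\beta=O^*(1)$.}
\end{equation}

Below $\alpha$ stands for $[\alpha]_\kappa$ in conditionings. Let $w_1,w_2,w_3$ be copies of $w$ over $(X,\alpha)$, with corresponding $b_i,m_i$. They are jointly independent of each other and of $(X,\alpha)$, and $|w_i-w_j|\approx1$ for $i\ne j$. So $b_1$ and $b_2$ are independent given $(w_1,w_2)$. Fix a growth point $\rho<\kappa$ of $\rho\mapsto H([w]_\rho)$.

\emph{Step 1: $[X]_\rho$ determines $[\alpha]_\rho$.} Let $w'$ be a copy of $w$ over $(X,\alpha,[w]_\rho)$, with corresponding $b',m'$. Then $(w,w')$ is independent of $(X,\alpha)$ and $|w-w'|\approx\delta^\rho$. Given $(w,w')$, the pair $(b,b')$ confines $X$ to a $\delta\times\delta^{1-\rho}$ parallelogram, so it has entropy $2-\rho$. Hence $b$ and $b'$ are independent given $(w,w',[b]_\rho)$.

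Since $m'=m+O^*(\delta^\rho)$, both $(w,b)$ and $(w',b')$ determine $[m]_\rho$. By (P2), so does $(w,w',[X]_\rho)$, and $w'$ can be dropped by independence. Therefore $(w_1,w_2,[X]_\rho)$ determines $[\alpha]_\rho$, and $w_1,w_2$ can be dropped too.

\emph{Step 2: after a refinement there is a non-random $\beta=O^*(1)$ such that $V=\alpha-\beta X^\perp$ satisfies $H([V]_\rho)\le(2-c)\rho$.} Let $(\tilde X,\tilde\alpha)$ be a copy of $(X,\alpha)$ over $(w_1,w_2,w_3,b_3)$, and put $t=\tilde X_1-X_1$. Then $X,t,w_1,w_2,w_3$ are jointly independent, $H(t)=1$ and $|t|\approx1$. We have $\tilde X-X=t(1,w_3)+O^*(\delta)$ and $(\tilde\alpha-\alpha)\cdot(1,w_3)=O^*(\delta^\rho)$. So, with $\beta=(\alpha_2-\tilde\alpha_2)/t$,
\[
\tilde\alpha-\alpha=\beta(\tilde X-X)^\perp+O^*(\delta^\rho).
\]
For $i=1,2$ this gives
\[
\tilde m_i-m_i=\beta(\tilde b_i-b_i)+O^*(\delta^\rho),\qquad \tilde b_i-b_i=t(w_3-w_i)+O^*(\delta).
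\]
Thus $(t,w_1,w_2,w_3,b_i)$ determines $[\beta]_\rho$ for both $i=1,2$. By (P2), so does $(t,w_1,w_2,w_3)$. Consequently $[\beta]_\rho$ is independent of $X$, and by Step 1 of $(X,[\alpha]_\rho)$.

The pair $([X]_\rho,[\tilde X]_\rho)$ determines $([t]_\rho,[w_3]_\rho)$, so
\[
H([\tilde X]_\rho\,|\,[X]_\rho,[\beta]_\rho)\ge\rho+c\rho-H([\beta]_\rho)\ge c\rho.
\]
Fix a typical value of $[\beta]_\rho$ and replace $\beta$ by its centre. Then $[V]_\rho$ is determined by $[X]_\rho$ and also by $[\tilde X]_\rho$. Hence
\[
H([V]_\rho)=H([\tilde X]_\rho)-H([\tilde X]_\rho\,|\,[V]_\rho)\le2\rho-c\rho.
\]
Fixing $[\beta]_\rho$ only refines the law of $(X,[\alpha]_\rho)$. So we may return to the corresponding refinement of the law of $(X,\alpha,w)$ and take new copies $w_1,w_2$.

\emph{Step 3.} The projection $V\cdot(1,w)=m-\beta b$ is determined by $(w,b)$ at scale $\delta^\rho$. Since $b_1$ and $b_2$ are independent given $(w_1,w_2)$,
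\begin{equation}\label{half}
2H([V\cdot(1,w)]_\rho\,|\,w)\le H([V]_\rho).
\end{equation}
The spread of $V$ over $(w,b)$ is $0$. Otherwise (P2), applied to $b_1$ and $b_2$, would contradict \eqref{nonflat}. So a copy $V'$ of $V$ over $(w,b)$ satisfies $|V-V'|\approx1$ and $(V-V')\cdot(1,w)=O^*(\delta^\rho)$. For $\rho'\le\rho$ the pair $([V]_{\rho'},[V']_{\rho'})$ therefore determines $[w]_{\rho'}$, whence $H([V]_{\rho'})\ge c\rho'/2$.

Let $E$ be the set of typical values of $[V]_\rho$. We have shown that $E$ and the law of $w$ satisfy the hypotheses of Theorem \ref{Bou} at scale $\delta^\rho$, with $c/2\le a\le2-c$, non-concentration exponent $c/2$, and any $\e>0$. As $w$ is independent of $[V]_\rho$, for a large set of $w$ the values of $[V]_\rho$ that occur with $w$ form a subset of $E$ with $\approx\#E$ elements. By \eqref{half}, its projection has covering number $\la(\#E)^{1/2}$. This contradicts Theorem \ref{Bou}.
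\end{proof}

The second lemma is an almost orthogonality estimate. Let $\delta\le L_1\le L\le1$ and $|\beta|L^2\la L_1$. For $\bar v=(\bar m,\bar w)$, the \emph{$\bar v$-lines} are the lines
\[
\tau\mapsto(\tau,\ a+(\bar m+\beta b)\tau,\ b+\bar w\tau),\qquad(a,b)\in\R^2.
\]
Exactly one of them passes through each point of $\R^3$.

\begin{lem}\label{orth}
Let $Z$ be a random point of $D=[0,L]\times[0,L_1]\times[0,L]$. Let $\bar v$ be a variable with $|\bar w|\lesssim1$, $|\bar m|L\la L_1$ and $H(Z|\bar v)=\vol D$. Let $|F(\tau,z)|\lesssim1$, and let the Fourier transform of $F$ in $z$ be supported in $\Xi\subset\{|\xi|\lesssim1/\delta\}$. Suppose that the mean of $F$ over $0\le\tau\le L$ along the $\bar v$-line through $Z$ has modulus $\approx1$. Then there are a value $\bar v_0$ of $\bar v$ and $\xi\in\R^2$ such that
\begin{equation}\label{osc}
\mathbb E\left|\frac1L\int_0^Le^{2\pi i(\xi\cdot(\bar v_0-\bar v)\tau-\xi_1\beta(\bar w_0-\bar w)\tau^2)}\,d\tau\right|\approx1.
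\end{equation}
Here $\xi$ lies in $\Xi'=\Xi+[-1/L_1,1/L_1]\times[-1/L,1/L]$ if $\beta=0$. In general, $\xi_1$ is the first coordinate of a point of $\Xi'$.
\end{lem}

\begin{proof}
Let $M$ be the supremum of the left side of \eqref{osc} over the admissible $\bar v_0$ and $\xi$. Let $\bar v_j$ be the values of $\bar v$, with probabilities $p_j$. Let $T_jF(a,b)$ be the mean of $F$ along the $\bar v_j$-line with parameters $(a,b)$.

Fix $\e>0$ and a Schwartz function $\varphi$ with $\varphi(0)=1$ and $\widehat\varphi$ supported in the unit ball. Put $G=F\cdot\varphi(\delta^\e z_1/L_1,\delta^\e z_2/L)$. This changes the means in question by $O^*(\delta^\e)$. The functions $T_jG$ have Lipschitz constants $\la1/\delta$. For typical $j$, some time slice of $D$ contains $\approx L_1L\delta^{-2}$ cubes of side $\delta$ in which $Z$ occurs with $\bar v_j$. On a time slice the map $z\mapsto(a,b)$ is bi-Lipschitz with constants $\approx1$. Hence
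\[
S:=\sum_jp_j\|T_jG\|_2^2\ga L_1L,\qquad\|G\|^2\lesssim\delta^{-2\e}L_1L,
\]
where the second norm is that of $L^2(L^{-1}d\tau\,dz)$ on $[0,L]\times\R^2$. A direct computation gives
\[
T_jT_k^*\phi(a,b)=\frac1L\int_0^L\phi\big(a+(\bar m_j-\bar m_k)\tau-\beta(\bar w_j-\bar w_k)\tau^2,\ b+(\bar w_j-\bar w_k)\tau\big)\,d\tau.
\]
This is a Fourier multiplier whose symbol is the integral in \eqref{osc}. The Fourier transforms of the $T_jG$ are supported on admissible $\xi$. By the Cauchy--Schwarz inequality, Plancherel's theorem and Schur's test,
\[
S^2\le\|G\|^2\Big\|\sum_jp_jT_j^*T_jG\Big\|^2\le\|G\|^2MS.
\]
So $M\ga\delta^{2\e}$ for every $\e>0$.
\end{proof}

\section{Means along lines}\label{linesec}

In this section $\ell=(u,v)\in\R^2\times\R^2$ is a bounded variable, identified with the line $\tau\mapsto(\tau,u+\tau v)$. The law of $(\ell,\tau)$ is a refinement of the product of a probability measure and Lebesgue measure on $[0,1]$, so $H(\tau|\ell)=1$. We put $z=u+\tau v$ and $Z=(\tau,z)$. For an interval $I$, let $f_I(\ell)$ be the mean of $f$ along $\ell$ over $I$.

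\begin{thm}\label{lines}
Suppose that for some $c>0$,
\begin{equation}\label{spread}
H([v]_\rho|Z)\ge c\rho\quad\text{for }0\le\rho\le1.
\end{equation}
Let $|f(\tau,z)|\lesssim1$, let the Fourier transform of $f$ in $z$ be supported in $\{|\xi|\sim1/\delta\}$, and suppose that $|f_{[\tau]_r}(\ell)|\approx1$ for $0\le r\le1$. Let $v'$ be a copy of $v$ over $Z$. Then there is a function $\vartheta=\vartheta(\ell)\in S^1$ such that $\vartheta\cdot(v'-v)=O^*(\delta)$ on a large event.
\end{thm}

The proof occupies the rest of this section. We may refine freely, since this only refines the law of $(\ell,v')$. Growth points will be those of $\rho\mapsto H([v]_\rho|Z)$.

A \emph{plank} over an interval $I$ is a set $\{(\tau,z):\tau\in I,\ z-u_0-\tau v_0\in E\}$. Here $u_0,v_0$ are bounded and $E$ is a rectangle with sides between $\delta$ and $O(|I|)$. Up to constant enlargements there are $\delta^{-O(1)}$ planks.

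\begin{lem}\label{planks}
Let $0\le r<1$. Let $Y$ be a function of $(\ell,[\tau]_r)$ which specifies $[\tau]_r$ and confines $Z$ to a cube of side $O(\delta^r)$. After a refinement there is a plank $W$ over $[\tau]_r$, a function of $(\ell,[\tau]_r)$, which contains the corresponding segment of $\ell$ and satisfies
\begin{equation}\label{factor}
H(Z|Y)=H(W|Y)+\vol W.
\end{equation}
Consequently $H(W|Y,Z)=0$ and $H(Z|Y,W)=\vol W$. All this remains true if $\tau$ is then resampled uniformly in $[\tau]_r$ and we refine again.
\end{lem}

\begin{proof}
Fix $Y$ and dilate, so that $r=0$. The density of a plank is the probability of the lines in it divided by its volume. Choose a plank of maximal density, assign its lines to it and remove them. Repeat with the remaining lines until half of the mass has been assigned. By pigeonholing, we may keep only chosen planks of given dimensions and of density $\sim\Delta$, with the same parameters for all values of $Y$. The maximal density decreases during the process. So among the retained lines every plank has density $\la\Delta$, and $W$ takes $\la(\Delta|W|)^{-1}$ values.

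Sample $\Delta^{-1}\delta^{-2}$ lines independently among those having a large set of times $\tau$. By Chernoff's inequality, with high probability every plank $W'$ contains $\la|W'|\delta^{-2}$ of them. The lines in a convex set lie in a plank of at most comparable volume. After near-duplicates are removed, Theorem \ref{WZ} therefore shows that $Z$ takes $\ga\Delta^{-1}\delta^{-3}$ values. Hence
\[
H(Z|Y)\ge H(W|Y)+\vol W\ge H(Z,W|Y)\ge H(Z|Y).
\]
Only the largeness of the sets of times was used, which gives the last assertion.
\end{proof}

\subsection*{The plane field}
Refining on $Z$, we may assume that the largest conditional probability, given $Z$, that $v$ lies in a strip of width $\delta^\rho$ is $\delta^{d(\rho)+o(1)}$. The function $d$ is non-decreasing and Lipschitz, and $d(0)=0$. Let $k_*$ be its last zero in $[0,1]$. In all further refinements:
\begin{equation}\label{gap}
\parbox{0.82\textwidth}{a strip of width $O^*(\delta^\rho)$ chosen as a function of $Z$ contains $v$ with probability $\la\delta^{d(\rho)}$, and $d(\rho)>0$ for $k_*<\rho\le1$.}
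\end{equation}
Write $v=(m,w)$ and $X=(\tau,z_2)$. Refine to a best strip of width $\delta^{k_*}$, and interchange the coordinates of $z$ if necessary. We obtain a bounded function $\alpha\in\R^2$ of $[Z]_1$ with
\begin{equation}\label{field}
m=\alpha\cdot(1,w)+O(\delta^{k_*}).
\end{equation}
In particular, $H([w]_\rho|Z)\ge c\rho$ for $\rho\le k_*$. We also note the following.
\begin{equation}\label{strips}
\parbox{0.82\textwidth}{If $Y$ determines two strips of width $O^*(\delta^\rho)$ containing $v$, and the spread of $v$ over $Y$ is at most $\sigma$, then the angle between the strips is $O^*(\delta^{\rho-\sigma})$.}
\end{equation}

The variation of $\alpha$ along segments of length $\delta^r$ is measured by
\[
k(r)=\max\{0\le\rho\le\min(k_*,1-r):H([\alpha]_\rho\,|\,\ell,[\tau]_r)=0\}.
\]
Given $r$, let $\bar\alpha$ be the centre of $[\alpha]_{k(r)}$. Put $\zeta=z_1-\bar\alpha\cdot X$, and call $(\tau,\zeta,z_2)$ the \emph{$r$-coordinates}. Along $\ell$ the height $\zeta$ has slope $\dot\zeta=m-\bar\alpha\cdot(1,w)=O(\delta^{k(r)})$. For $0\le\rho\le1-r-k(r)$ define the \emph{cell} and the \emph{slab}
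\[
C_{r,\rho}=([\alpha]_{k(r)},\ [X]_{r+\rho},\ [\zeta]_{r+k(r)+\rho}),\qquad S_r=C_{r,0}.
\]
We regard these as boxes containing $Z$. The cell $C_{r,\rho}$ is determined by $Z$ and also by $(\ell,[\tau]_{r+\rho})$. When we use $S_r$, we refine so that it is a function of each of $[Z]_1$ and $(\ell,[\tau]_r)$.

We say that $Z$ \emph{fills} a cell $C$ given $Y$ if $H(Z|Y,C)=\vol C$. Then $Y$ and $Z$ are independent given $C$.

\begin{lem}\label{fill}
Let $0\le r<1$.
\begin{enumerate}
\item[(i)] $H(Z|S_r)=\vol S_r$.
\item[(ii)] For $0<\e\le1-r-k(r)$ there is $\eta>0$ with the following property. If $Y$ is a function of $(\ell,[\tau]_r)$ which includes $S_r$, and $H(Y|S_r)\le\eta$, then $Z$ fills $C_{r,\e}$ given $Y$.
\item[(iii)] If $\sigma$ is a growth point with $k(r)+\sigma<k_*$ and $r+k(r)+\sigma\le1$, then $C_{r,\sigma}$ determines $[\alpha]_{k(r)+\sigma}$.
\end{enumerate}
\end{lem}

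\begin{proof}
Let $Y$ be any function of $(\ell,[\tau]_r)$ which includes $S_r$, and let $W$ be given by Lemma \ref{planks}. Let its rectangle $E$ have sides $\approx\delta^{r+\rho_1}$ and $\approx\delta^{r+\rho_2}$, where $\rho_2\le\rho_1\le1-r$. Let $\sigma$ be the spread of $v$ over $(Y,Z)$.

The pair $(Y,Z)$ determines $W$, and $W$ confines $v$ to a translate of $O(\delta^{-r})E$. Hence $\rho_2\le\sigma$, and $d(\rho_1)\le H(Y|Z)$ by \eqref{gap}. Put $\rho_0=\min(\rho_1,k_*)$. By \eqref{strips}, the long side of $E$ makes an angle $O^*(\delta^{\rho_0-\sigma})$ with $(\alpha_2,1)$. Since $E$ is a function of $(\ell,[\tau]_r)$, this and \eqref{field} give
\begin{equation}\label{kr}
k(r)\ge\rho_0-\sigma.
\end{equation}

Let $\rho\ge\sigma+\rho_1-\rho_0$. A time slice of $C_{r,\rho}$ is spanned by $\delta^{r+\rho}(\bar\alpha_2,1)$ and $\delta^{r+k(r)+\rho}(1,0)$. By the above, both vectors have length $\la\delta^{r+\rho_2}$ and component $\la\delta^{r+\rho_1}$ along the short side of $E$. During the time $\delta^{r+\rho}$ the line $\ell$ stays in a constant enlargement of both the cell and the plank. So a translate of the cell fits into an $O^*(1)$ dilate of $W$, and $W$ meets $\la|W|/|C_{r,\rho}|$ cells. Since $H(Z|Y,W)=\vol W$, we conclude:
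\begin{equation}\label{fills}
\text{$Z$ fills $C_{r,\rho}$ given $Y$ whenever $\sigma+\rho_1-\rho_0\le\rho\le1-r-k(r)$.}
\end{equation}

For (i) take $Y=S_r$. Then $H(Y|Z)=0$, so $\sigma=0$ and $\rho_1=\rho_0$.

For (ii) we have $H(Y|Z)\le\eta$. So $\sigma\le\eta/c$ by \eqref{spread}, and $\rho_1-\rho_0\to0$ as $\eta\to0$ by \eqref{gap}.

For (iii) let $\sigma$ now be the given growth point, and take
\[
Y=(S_r,[w]_\sigma,[\dot\zeta]_{k(r)+\sigma}).
\]
By \eqref{field}, $Y$ is determined by $(Z,[v]_\sigma)$. So the spread of $v$ over $(Y,Z)$ is at most $\sigma$. By \eqref{kr}, $\rho_0<k_*$, hence $\rho_1=\rho_0$. Thus $Z$ fills $C=C_{r,\sigma}$ given $Y$. Let $Y'$ be a copy of $Y$ over $Z$. Then
\[
H(Y,Y'|C)\le2H(Y|C)=2H(Y|Z)=H(Y,Y'|Z),
\]
so $(Y,Y')$ and $Z$ are independent given $C$. The two values of $w$ are at distance $\approx1$, so $(Y,Y')$ determines $[\alpha]_{k(r)+\sigma}$. So does $Z$, and (P2) finishes the proof.
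\end{proof}

\begin{lem}\label{cont}
The function $k$ is continuous on $[0,1]$.
\end{lem}

\begin{proof}
Continuity at $1$ is clear. Let $r<r'<1$. By definition $k(r')\ge\min(k(r),1-r')$, so it suffices to prove $k(r)\ge k(r')-3(r'-r)/c$.

Let $\tilde\tau$ be a copy of $\tau$ over $(\ell,[\tau]_r)$, and let $\tilde S$ be the slab $S_{r'}$ of $(\ell,\tilde\tau)$. The point $Z$ lies in an $O(\delta^{r-r'})$ dilate of $\tilde S$. By Lemma \ref{fill}(i),
\[
H(\tilde S,Z)\le H(S_{r'})+\vol S_{r'}+3(r'-r)=H(Z)+3(r'-r).
\]
So the spread of $v$ over $(\tilde S,Z)$ is at most $3(r'-r)/c$. Each of $\tilde S$ and $Z$ gives a strip of width $O(\delta^{k(r')})$ containing $v$. By \eqref{strips} and \eqref{field}, $(\ell,\tilde S)$ determines $[\alpha]_\rho$ for $\rho\le k(r')-3(r'-r)/c$. As $\tilde S$ and $\alpha$ are independent given $(\ell,[\tau]_r)$, the claim follows.
\end{proof}

Let $r_0$ be the least $r$ with $r+k(r)=1$, and put $k_0=k(r_0)$. If $r_0=0$, then $k_*=1$ and $\ell$ determines $[\alpha]_1$. Theorem \ref{lines} then holds with $\vartheta$ parallel to $(1,-\alpha_2)$. \emph{From now on we assume $r_0>0$ and derive a contradiction.}

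The function $k$ is non-decreasing on $[0,r_0]$. For $r\le r'\le r_0$, the heights in the $r$- and $r'$-coordinates differ by $(\bar\alpha'-\bar\alpha)\cdot X$, where $|\bar\alpha'-\bar\alpha|\lesssim\delta^{k(r)}$. It follows that
\begin{equation}\label{nest}
C_{r',\rho'}\text{ determines }C_{r,\rho}\quad\text{if }r\le r'\le r_0\text{ and }r+\rho\le r'+\rho'.
\end{equation}

\begin{lem}\label{freq}
Let $r<r_0$. After a refinement there is a function $F$, depending on $S_r$, with $|F|\lesssim1$ and $|F_{[\tau]_r}(\ell)|\approx1$. In the $r$-coordinates its Fourier transform in $(\zeta,z_2)$ is supported in $\{|\xi|\sim1/\delta,\ |\xi_2|\la\delta^{k(r)-1}\}$.
\end{lem}

\begin{proof}
Work in the $r$-coordinates. Split $f$ smoothly into the part with $|\xi_2|\lesssim\delta^{k(r)-1}$ and $O(\log(1/\delta))$ parts on which $|\xi_2|$ has a larger dyadic size. All parts are $O(1)$. After a refinement, one of them satisfies $|F_{[\tau]_r}(\ell)|\approx1$. We must exclude that $|\xi_2|\approx\delta^{\rho-1}$ on this part for some $0\le\rho<k(r)$.

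Let $\e=(1-r-k(r))/2$, and let $0<\eta<\min(\e,k(r)-\rho)$ be small. By Lemma \ref{fill}(ii), $Z$ fills $C_{r,\e}$ given $(S_r,[w]_{2\eta})$. Moreover,
\begin{equation}\label{wsp}
c\eta\le H([w]_\eta|S_r,Z)=H([w]_\eta|S_r)+H(Z|S_r,[w]_\eta)-H(Z|S_r).
\end{equation}
Apply Lemma \ref{planks} to $S_r$, $(S_r,[w]_\eta)$ and $(S_r,[w]_{2\eta})$. Then resample $\tau$ uniformly in $[\tau]_r$, keeping $S_r$ as a function of $(\ell,[\tau]_r)$. The identities \eqref{factor} and the shapes of the planks are unchanged. So the filling property and \eqref{wsp} persist.

Put $L=\delta^{1-\rho-\eta}$ and $L_1=\delta^{1-\eta}$. By the triangle inequality we may refine so that $|F_I(\ell)|\approx1$ for the dyadic interval $I\ni\tau$ of length $\sim L$. Dyadic $L\times L_1\times L$ boxes $D$ tile the cells $C_{r,\e}$. So $Z$ fills its box $D$ given $(S_r,[w]_{2\eta})$.

Fix typical $S_r$ and $D$, and let $\bar w$ be the centre of $[w]_{2\eta}$. Replace $\ell$ by the line through $Z$ with direction $\bar v=(0,\bar w)$. By Bernstein's inequality, this changes the mean of $F$ over $I$ by
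\[
O^*\big(L\delta^{k(r)}\delta^{-1}+L\delta^{2\eta}\delta^{\rho-1}\big)=O^*\big(\delta^{k(r)-\rho-\eta}+\delta^\eta\big).
\]
Lemma \ref{orth} therefore applies with $\beta=0$. It gives $|\xi_2(\bar w-\bar w_0)|\la1/L$ on a large event, with $|\xi_2|\approx\delta^{\rho-1}$. That is, $|w-\bar w_0|\la\delta^\eta$, which contradicts \eqref{wsp}.
\end{proof}

\begin{lem}\label{contact}
After a refinement there are $r'<r_0$ and functions $\alpha^0,\beta$ of $S_{r'}$ with
\begin{equation}\label{cform}
\alpha=\alpha^0+\beta X^\perp+O^*(\delta^{k_0}),
\end{equation}
such that one of the following holds for all $r'<r<r_0$:
\begin{enumerate}
\item[(a)] $\beta=0$ and $k(r)=k_*$;
\item[(b)] $|\beta|\approx\delta^{k(r)-r}$ and $k(r)>0$.
\end{enumerate}
\end{lem}

\begin{proof}
If $k(r')=k_*$ for some $r'<r_0$, then (a) holds with $\alpha^0=\bar\alpha$. So assume that $k<k_*$ on $[0,r_0)$. For $r<r_0$ and small growth points $\sigma$, Lemma \ref{fill}(iii) gives $k(r+\sigma)\ge k(r)+\sigma$. Hence $k$ is strictly increasing on $[0,r_0]$.

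Choose a growth point $\sigma<k_0-k(r_0/2)$. By Lemma \ref{fill}(ii) with $r=0$, we can take it so small that $[w]_\sigma$ and $Z$ are independent given $C_{0,r_0/2}$. Choose $r\in(r_0/2,r_0)$ with $k(r)=k_0-\sigma$. For $r_1<r$, Lemma \ref{fill}(iii) and \eqref{nest} show that $C_{r,\sigma}$ determines $[\alpha]_{k(r_1)+\sigma}$. Letting $r_1\uparrow r$, we see that $C_{r,\sigma}$ determines $[\alpha]_{k_0}$.

Since $r+k_0<1$, by Lemma \ref{cont} there is $r'\in(r,r_0)$ with $r'+k(r')\ge r+k_0$. The slab $S_{r'}$ is then no thicker than the cell $C_{r,\sigma}$. As in \eqref{nest}, $(S_{r'},[X]_{r'+\sigma})$ determines $C_{r,\sigma}$, and therefore $[\alpha]_{k_0}$. In other words, inside $S_{r'}$ the field does not depend on the height.

Fix a typical $S_{r'}$ and use the $r'$-coordinates. We apply Lemma \ref{rigid} with $\delta^\sigma$ in place of $\delta$ and $\kappa=(k_0-k(r'))/\sigma\in(0,1]$. We apply it to $w$, to $X$ rescaled to the unit square, and to $\delta^{-k(r')}(\alpha-\bar\alpha)$. Let us check the hypotheses.

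The rescaled $X$ has full entropy by Lemma \ref{fill}(i). The variable $[w]_\sigma$ is independent of $Z$ by the choice of $\sigma$ and \eqref{nest}, and it satisfies the required lower bounds by \eqref{spread} and \eqref{field}. Let $b$ be the rescaled intercept of Lemma \ref{rigid}. By the previous paragraph and \eqref{field}, $[\dot\zeta]_{k_0}$ is determined by $([w]_\sigma,[b]_\sigma,[\tau]_{r'+\sigma})$. But $\dot\zeta$, $w$ and $b$ are functions of $\ell$, and $\tau$ is independent of $\ell$ given $S_{r'}$. So $([w]_\sigma,[b]_\sigma)$ determines $[\dot\zeta]_{k_0}$, which is the last hypothesis.

Lemma \ref{rigid} and (P3) now give \eqref{cform}. We pigeonhole the size of $|\beta|$. Along $\ell$ we have $\alpha_2=\alpha^0_2-\beta\tau+O^*(\delta^{k_0})$. So for $r'<r<r_0$ and $\rho\le k_0$, the pair $(\ell,[\tau]_r)$ determines $[\alpha]_\rho$ exactly when $|\beta|\delta^r\la\delta^\rho$. Since $0<k(r)<k_0$, this gives (b).
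\end{proof}

\begin{proof}[End of the proof of Theorem \ref{lines}]
Take $r',\alpha^0,\beta$ from Lemma \ref{contact}, and put
\[
e=m-\alpha^0\cdot(1,w)-\beta u_2.
\]
This is a function of $(\ell,[\tau]_{r'})$. Since $X^\perp\cdot(1,w)=u_2$, we have $e=O^*(\delta^{k_0})$ by \eqref{field} and \eqref{cform}.

Let $\e=(r_0-r')/2$. Take $r\in(r'+\e,r_0)$ close to $r_0$, so that $\eta=1-r-k(r)>0$ is as small as we wish. The variable
\[
Y=(S_{r'},[w]_{2\eta},[e]_{k(r)+2\eta})
\]
satisfies $H(Y|S_{r'})\le4\eta$. By Lemma \ref{fill}(ii), $Y$ and $Z$ are independent given $C_{r',\e}$. By \eqref{nest} they are independent given $S_r$. By Lemma \ref{fill}(i), $Z$ therefore fills $S_r$ given $Y$.

Take $F$ from Lemma \ref{freq}. Fix a typical $S_r$ and use the $r$-coordinates with the origin at its corner. Then $S_r$ is a box $D$ as in Lemma \ref{orth}, with $L\sim\delta^r$ and $L_1\sim\delta^{1-\eta}$, and $|\beta|L^2\la L_1$. In these coordinates $\ell$ has the form
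\[
\tau\mapsto\big(\tau,\ a+(e+\alpha^1\cdot(1,w)+\beta b)\tau,\ b+w\tau\big)
\]
for a fixed vector $\alpha^1=O^*(\delta^{k(r)})$.

Let $\bar w,\bar e$ be the centres of the intervals in $Y$, and put $\bar v=(\bar e+\alpha^1\cdot(1,\bar w),\bar w)$. Over $[0,L]$, the $\bar v$-line through $Z$ differs from $\ell$ by $O^*(\delta^{2\eta}L_1)$ in $\zeta$ and by $O(\delta^{2\eta}L)$ in $z_2$. By the frequency support of $F$, the two means of $F$ differ by $O^*(\delta^\eta)$. So Lemma \ref{orth} applies and gives \eqref{osc}.

In case (a) we have $\beta=0$, $|\xi|\sim1/\delta$ and $|\xi_2|\la\delta^{k(r)-1}$. By \eqref{osc}, $|\xi\cdot(\bar v-\bar v_0)|\la1/L$ on a large event. The same bound holds with the direction $(\dot\zeta,w)$ of $\ell$ in place of $\bar v$. So on a large event $v$ lies in a strip of width $O^*(\delta/L)=O^*(\delta^{k_*+\eta})$ which depends only on $S_r$. This contradicts \eqref{gap}.

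In case (b) we have $k(r)>0$, so $|\xi_1|\sim1/\delta$ and $|\xi_1\beta|L^2\approx\delta^{-\eta}$. By van der Corput's lemma, the normalized integral in \eqref{osc} is $O^*((\delta^{-\eta}|\bar w-\bar w_0|)^{-1/2})$. Hence $|w-\bar w_0|\la\delta^\eta$ on a large event. This contradicts $H([w]_\eta|Z)\ge c\eta$.
\end{proof}

\section{Projections}\label{projections}

We first show how to raise the dimension by one in the conclusion of Theorem \ref{lines}. Note that $\det h=(-1)^{n-1}$ holds exactly when $g-h$ is singular for all $g\in SO(n)$.

\begin{lem}\label{lift}
Let $n\ge3$. Let $U,U'$ be variables with values in a set on which bounded $\R^n$-valued functions $x,y$ are given. Write $x',y'$ for their values at $U'$, and $\Delta x=x'-x$, $\Delta y=y'-y$. Let $g\in SO(n)$ and $e\in S^{n-1}$ be random, put $Z'=(g,x'-gy')$, and suppose that
\begin{enumerate}
\item[(a)] $H(g,e|U)=H(g,e|U')=N+n-1$;
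\item[(b)] $\Delta x=g\Delta y+O^*(\delta)$ and $|\Delta y|\approx1$;
\item[(c)] $H(U'|U,g,e)=H(U'|Z')=:\phi$.
\end{enumerate}
Suppose that $h\in O(n)$ is a function of $(U,e,ge)$ with $\det h=(-1)^n$, $he=ge+O^*(\delta)$ and $\Delta x=h\Delta y+O^*(\delta)$. Then there is a function $h'=h'(U)\in O(n)$ with $\det h'=(-1)^{n-1}$ such that $\Delta x=h'\Delta y+O^*(\delta)$ on a large event.
\end{lem}

\begin{proof}
Put $\omega=(e,ge)$. By (b), $(U,g)$ determines $Z'$, so $H(U'|U,g)\le\phi$. By (c), $e$ is then independent of $(U,U',g)$.

\emph{Step 1: $H(g|U,U',\omega)\ge\dim SO(n-2)$.} Let $g^*$ be a copy of $g$ over $(U',\omega)$. By (a) it is independent of $(U,U')$ given $\omega$. Up to errors $O^*(\delta)$, the map $h^{-1}g^*$ fixes $e$ and has determinant $(-1)^{n-2}$ on $e^\perp$. So it fixes a plane, and $h-g^*$ has rank at most $n-2$. Now
\[
x'-g^*y'=x-g^*y+(h-g^*)\Delta y+O^*(\delta),
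\]
so this vector has entropy at most $n-2$ given $(U,\omega,g^*)$. Thus $H(U'|U,\omega)\le n-2+\phi$, and
\[
H(g|U,U',\omega)=H(g|U,\omega)+\phi-H(U'|U,\omega)\ge\dim SO(n-1)-(n-2).
\]

\emph{Step 2: a chain of copies.} Take successively
\begin{itemize}
\item a copy $g_1$ of $g$ over $(U,U',\omega)$,
\item a copy $e_1$ of $e$ over $(U,U',g_1)$,
\item a copy $(U'',g_2)$ of $(U',g_1)$ over $(U,e_1,g_1e_1)$.
\end{itemize}
Both $(\Delta x,\Delta y)$ and $(x''-x,y''-y)$ lie within $O^*(\delta)$ of the graph of the orthogonal map $h(U,e_1,g_1e_1)$. So they are orthogonal, up to $O^*(\delta)$, for the bilinear form $q$ of $|x|^2-|y|^2$.

Given $(U,U',g,e)$, let $K\cong SO(n-2)$ be the group fixing $e$ and $\Delta y$. Up to $O^*(\delta)$, the triple $(g^{-1}g_1,e_1,g_1^{-1}g_2)$ lies in the compact connected manifold
\[
K\times\{(e_1,k)\in S^{n-1}\times SO(n):ke_1=e_1\}.
\]
By Step 1 and the chain rule, its entropy equals the dimension of this manifold.

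The analytic map $(k_1,e_1,k)\mapsto k_1k\in SO(n)$ is a submersion somewhere. For odd $n$ it is onto. For even $n$, take $k_1=\mathrm{id}$ and a rotation $k$ whose fixed space is exactly a plane $\Pi\ni e_1$ orthogonal to $e$ and $\Delta y$. Varying $(e_1,k)$ gives all tangent directions except the rotation of $\Pi$, and $K$ supplies that one.

Hence the Jacobian is at least $\delta^\e$ off a set of measure $\delta^{c'\e}$, for some $c'>0$ and all $\e>0$. Therefore $H(g_2|U,U',g)=N$. By (c), $U''$ has entropy $\phi$ given $g_2$ and all earlier variables. Thus
\[
H(g_2,U''|U,U',g)=N+\phi\ge H(g_2,U''|U).
\]
So $(g_2,U'')$ and $(U',g)$ are independent given $U$.

\emph{Step 3.} We use the following fact. If $\Sigma\subset S^{2n-1}$ is covered by $M$ balls of radius $r$, then the rotations whose graph passes within $r$ of $\Sigma$ have Haar measure $\lesssim Mr^{n-1}$.

Take $n$ copies of $(g_2,U'')$ over $(U,U',g)$, and let $V_1,\dots,V_n\in\R^{2n}$ be the corresponding vectors $(x''-x,y''-y)$. Each $V_i$ has length $\approx1$. It lies within $O^*(\delta)$ of the graph of a rotation which has entropy $N$ given $U,U',g$ and the earlier copies. The unit sphere of the span of the earlier vectors is covered by $O(r^{2-n})$ balls of radius $r$. By the fact, $V_i$ is at distance $\approx1$ from that span.

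It follows that $(\Delta x,\Delta y)$ lies within $O^*(\delta)$ of the $n$-plane $\Lambda$ which is $q$-orthogonal to $V_1,\dots,V_n$. The copies are jointly independent of $(U',g)$ given $U$. So by (P2) we may assume that $\Lambda$ is a function of $U$.

Let $\mu$ be the maximum of $|q(V,V)|$ over the unit vectors $V\in\Lambda$. The unit vectors of $\Lambda$ with $q(V,V)=O^*(\delta)$ are covered by $\la\delta^{1-n}(\delta/\mu)^{1/2}$ balls of radius $\delta$. By (b), the graph of $g$ passes within $O^*(\delta)$ of one of them. As $H(g|U)=N$, the fact gives $\mu\la\delta$. Thus $\Lambda$ is within $O^*(\delta)$ of the graph of some $h'(U)\in O(n)$.

Finally, $\det(g-h')=O^*(\delta)$ for a large set of $g$. So this polynomial vanishes identically on $SO(n)$, and $\det h'=(-1)^{n-1}$.
\end{proof}

Let $\Theta=(g_0,e_1,\dots,e_n)$ consist of a rotation $g_0\in SO(n)$ and an orthonormal basis, and let $\Pi$ be the span of $e_1,e_2$. For $\tau\in[0,1]$, let $k_\tau$ rotate $\Pi$ by the angle $2\arctan\tau$ and fix $\Pi^\perp$. Put $g=g_0k_\tau$. If $(\Theta,\tau)$ is uniformly distributed, so is $(g,e_1,\dots,e_n,\tau)$.

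\begin{prop}\label{plank}
Let $U=(x,y)\in\R^{2n}$ be a bounded variable. Let the law of $(U,\Theta,\tau)$ be a refinement of the product of a probability measure and the uniform measure. Put $z=P_gU$ and $Z=(g,z)$, and suppose that $H([U]_\rho|Z)\ge c\rho$ for $0\le\rho\le1$, with $c>0$.

Let $|f(\Theta,\tau,z)|\lesssim1$. Let its Fourier transform in $z$ be supported where $|\xi|\lesssim1/\delta$ and the component of $\xi$ in $g(\Pi)$ has length $\gtrsim1/\delta$. Suppose that, with $U$ and $\Theta$ held fixed, the means of $f(\Theta,\cdot,P_{g_0k_\cdot}U)$ over all dyadic intervals containing $\tau$ are $\approx1$.

Then there are $h\in O(n)$ and $z_0\in\R^n$ such that $P_hU=z_0+O^*(\delta)$ with probability $\ga\delta^{H(z|g)-(n-1)}$.
\end{prop}

\begin{proof}
By Fubini's theorem we can choose one value of $\Theta$ in each $\delta$-cube so that the law of $(U,[\Theta]_1,[\tau]_1)$ is only refined. So we may treat $\Theta$ as a variable.

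The tuple $(e_1,\dots,e_n,\tau)$ is independent of $(U,g)$. Also, $n$ copies of $e_1$ over $(U,g)$ have determinant $\approx1$ in modulus. Subadditivity of entropy then gives
\begin{equation}\label{gen}
H([y\cdot e_1]_\rho\,|\,\Theta,\tau,z)\ge H([U]_\rho|Z)/n\ge c\rho/n.
\end{equation}

The component of $z$ orthogonal to $g(\Pi)=g_0(\Pi)$ does not depend on $\tau$. Fix $\Theta$, and fix this component up to an error $\delta^{1+o(1)}$ small enough to preserve the means of $f$. Identify $\Pi$ and $g_0(\Pi)$ with $\mathbb C$ using the bases $(e_1,e_2)$ and $(g_0e_1,g_0e_2)$. Let $\mathbf x,\mathbf y,\mathbf z$ be the corresponding components of $x,y,z$. Then
\[
\mathbf z=\mathbf x-\frac{1+i\tau}{1-i\tau}\,\mathbf y,\qquad(1-i\tau)\mathbf z=u+\tau v,
\]
where $u=\mathbf x-\mathbf y$ and $v=-i(\mathbf x+\mathbf y)$. By \eqref{gen}, Theorem \ref{lines} applies to these lines.

Let $U'$ be a copy of $U$ over the data just fixed and the point $(\tau,u+\tau v)$. Together these determine, and are determined by, $(\Theta,\tau,z)$. We have
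\[
\Delta x=g\Delta y+O^*(\delta),\qquad|\Delta y|\approx1,\qquad H(U'|U,\Theta,\tau)=H(U|Z).
\]
In particular, $(e_1,\dots,e_n,\tau)$ is independent of $(U,U',g)$.

By Theorem \ref{lines}, on a large event $\vartheta\cdot\Delta v=O^*(\delta)$, and hence also $\vartheta\cdot\Delta u=O^*(\delta)$. These two relations say that, up to $O^*(\delta)$, $\Delta\mathbf x$ is the reflection of $\Delta\mathbf y$ in the line $\R\vartheta$.

Put $\Theta_j=(e_i,ge_i)_{i>j}$. We claim that for $j=2,\dots,n$ there is a function $h_j\in O(n)$ of $(U,\Theta_j)$ such that, on a large event,
\[
\det h_j=(-1)^{j-1},\quad h_je_i=ge_i+O^*(\delta)\ \text{ for }i>j,\quad\Delta x=h_j\Delta y+O^*(\delta).
\]
We have just found such an $h_2$ as a function of $(U,\Theta)$. Given $\Theta_2$, the variable $\Theta$ has two more degrees of freedom, and it has entropy $2$ given $(U,U',g,\Theta_2)$. So it is independent of $(U,U',g)$ given $\Theta_2$, and (P2) gives the claim for $j=2$.

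To pass from $j-1$ to $j$, fix $\Theta_j$ and the numbers $z\cdot ge_i$, $i>j$. These numbers are determined by $(U,\Theta_j)$ and also by $(U',\Theta_j)$. Apply Lemma \ref{lift} in dimension $j$, with $e=e_j$. The vectors are the components of $y$ in the span of $e_1,\dots,e_j$ and of $x$ in its image under $g$. The hypotheses (a)--(c) follow from the independence and the three relations above. The component of $\Delta y$ has length $\approx1$ because $e_1$ is independent of $\Delta y$. The lemma and (P3) give $h_j$.

Thus $P_h(U'-U)=O^*(\delta)$ with $h=h_n(U)$. Given $(U,U')$, the relation $\Delta x=g\Delta y+O^*(\delta)$ leaves $g$ entropy at most $N-(n-1)$. So $H(U'|U)\ge H(U|Z)+n-1$. For a typical $U$, the values of $U'$ that occur with it therefore have total probability
\[
\ga\delta^{H(U)-H(U|Z)-(n-1)}=\delta^{H(z|g)-(n-1)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{proj}]
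Write $\|\lambda\|=\lambda(\R^{2n})$. By \eqref{wolff}, $\|\lambda\|\lesssim1$. Let $\psi$ be a real radial Schwartz function generating a Littlewood--Paley decomposition, with $\widehat\psi$ supported in $\{1/2\le|\xi|\le2\}$. Put $\psi_\delta=\delta^{-n}\psi(\cdot/\delta)$ and $F_\delta(g,\cdot)=P_{g\sharp}\lambda*\psi_\delta$. We claim that there is $\eta>0$ such that, for all small $\delta$ and all $\lambda$ satisfying \eqref{wolff},
\begin{equation}\label{decay}
\iint_{\{|F_\delta|\ge\delta^\eta\}}|F_\delta(g,z)|\,dz\,d\theta_ng\le\delta^\eta\|\lambda\|.
\end{equation}

Suppose that this fails along a sequence with $\eta\to0$ and $\delta\to0$. After a reflection in $y$, we may restrict $g$ to $SO(n)$. Let $G$ be the set in \eqref{decay}. Choose a smooth $\chi\ge0$ vanishing on $[0,1/2]$ and define
\[
\widehat{\psi^\Pi}(\xi)=\widehat\psi(\xi)\,\chi(|\pi_\Pi\xi|^2/|\xi|^2),
\]
where $\pi_\Pi$ is the orthogonal projection. Normalize $\chi$ so that the mean of $\psi^\Pi$ over all planes $\Pi$ is $\psi$. Put
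\[
f(\Theta,\tau,\cdot)=(1_G\sgn F_\delta)(g,\cdot)*\psi_\delta^{g(\Pi)}.
\]

Let $U$ have law $\lambda/\|\lambda\|$, and let $(\Theta,\tau)$ be uniform and independent of $U$. Then $\mathbb Ef(\Theta,\tau,P_gU)\ge2\e_0$ with $\e_0\approx1$. We round $U$ to the grid $\delta^2\mathbb Z^{2n}$, which changes $f$ by $O(\delta)$. For a large set of $(U,\Theta)$, the mean in $\tau$ is at least $\e_0$. Remove the maximal dyadic intervals on which the mean is at most $\e_0/2$. A set of $\tau$ of measure $\gtrsim\e_0$ remains, and we refine to this event.

Now $f\ge\e_0/2$ almost surely. By the rapid decay of the kernels, $z=P_gU$ is within $O^*(\delta)$ of a point where $|F_\delta(g,\cdot)|\ga1$. So a ball of radius $O^*(\delta)$ about $z$ has $P_{g\sharp}\lambda$ measure $\ga\delta^n$. Writing $\|\lambda\|\approx\delta^l$, we get $H(z|g)\le n-l$. By \eqref{wolff} with $a=R\sim\delta$, we have $H([U]_1)\ge n+\gamma-l$. Hence $H([U]_1|Z)\ge\gamma$.

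Let $c=\gamma/2$, and let $\rho_0$ maximize $c\rho-H([U]_\rho|Z)$ on $[0,1]$. Put $Q=[U]_{\rho_0}$ and $R=\delta^{\rho_0}$. Then $\rho_0<1$, $H(Q|Z)\le c$, and
\[
H([U]_{\rho_0+\rho}\,|\,Q,Z)\ge c\rho\quad\text{for }0\le\rho\le1-\rho_0.
\]
Moreover,
\[
H(z|g,Q)=H(z|g)+H(Q|Z)-H(Q)\le n-l+c-H(Q).
\]

Fix a typical $Q$ and rescale it to the unit cube. Proposition \ref{plank} applies with $\delta/R$ in place of $\delta$. The digits of $g$ below this scale are independent of the other data, so they do not affect $H(z|g,Q)$. We obtain $h$ and $z_0$ such that the set $\{U\in Q:P_hU=z_0+O^*(\delta)\}$ has $\lambda$ measure
\[
\ga\delta^l\,\delta^{H(Q)}\,\delta^{H(z|g,Q)}(R/\delta)^{n-1}\ge\delta^{1+c}R^{n-1}.
\]
This contradicts \eqref{wolff} and proves \eqref{decay}.

We have $\|F_\delta(g,\cdot)\|_1\lesssim\|\lambda\|$ and $\|F_\delta\|_\infty\lesssim\delta^{-n}$. So \eqref{decay} gives
\[
\iint|F_\delta|^p\,dz\,d\theta_ng\lesssim(\delta^{\eta(p-1)}+\delta^{\eta-n(p-1)})\|\lambda\|\lesssim\delta^{\eta'}\|\lambda\|
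\]
for some $p>1$ and $\eta'>0$.

If $|g-g'|\le\delta^{n+1}$, then $F_\delta(g,\cdot)-F_\delta(g',\cdot)$ is $O(1)$ and has $L^1$ norm $O(\delta^n\|\lambda\|)$. Averaging over such $g'$, we obtain
\[
\iint|F_\delta|^p\,dz\,d\theta g\lesssim(\delta^{\eta'-(n+1)\e}+\delta^n)\|\lambda\|.
\]
Choose $\e<\eta'/(n+1)$ and sum the $L^p$ norms over small dyadic $\delta$. The remaining low frequency part is bounded and has $L^1$ norm $O(\|\lambda\|)$. This proves the absolute continuity and \eqref{Lp}.
\end{proof}

\section{Intersections}\label{intersections}

\begin{proof}[Proof of Theorem \ref{inter}]
We use the upper density theorem \cite[Theorem 6.2]{M95}. Up to null sets, $A$ and $B$ are countable unions of compact pieces on which constant multiples $\mu,\nu$ of $\mathcal H^s,\mathcal H^t$ satisfy $\mu(B(x,r))\le r^s$ and $\nu(B(y,r))\le r^t$. It is enough to treat one pair of pieces, which we may place in $[0,1)^n$.

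Put $\lambda=\mu\times\nu$ and $\gamma=(s+t-n)/2$. By Fubini's theorem, in either order, the left side of \eqref{wolff} is at most
\begin{equation}\label{prodbound}
\min(a^sR^t,a^tR^s)\le(aR)^{(s+t)/2}\le a^{1+\gamma}R^{n-1}.
\end{equation}
So Theorem \ref{proj} applies. Let $p$, $\e$ and $\theta$ be as there.

Let $Q\subset[0,1)^{2n}$ be a dyadic cube of side $r$. Rescale the restriction $\lambda_Q$ of $\lambda$ to the unit cube and multiply it by $r^{-(s+t)}$. The result is again such a product measure. So $F_Q(g,\cdot)=P_{g\sharp}\lambda_Q$ satisfies
\[
\iint F_Q(g,z)^p\,dz\,d\theta g\lesssim r^{(p-1)(s+t-n)}\lambda(Q).
\]
For $\sigma<s+t-n$ it follows that, for $\theta$ almost all $g$,
\begin{equation}\label{sum}
\sum_{k\ge0}\ \sum_{Q\text{ of side }2^{-k}}2^{k\sigma(p-1)}\int F_Q(g,z)^p\,dz<\infty.
\end{equation}
Here the integral is taken to be infinite for a measure which is not absolutely continuous. Let $E$ be the set of $g$ for which \eqref{sum} fails for some rational $\sigma<s+t-n$. The integrals are lower semicontinuous in $g$, so $E$ is a Borel set. It is null for every admissible $\theta$. By Frostman's lemma, $\dim E\le N-\e$.

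Let $g\notin E$ and $F=P_{g\sharp}\lambda$. Disintegrate $\lambda=\int\lambda_zF(z)\,dz$ into probability measures $\lambda_z$ on $P_g^{-1}\{z\}\cap(A\times B)$. For almost all $z$ with $F(z)>0$, we have $\lambda_z(Q)=F_Q(g,z)/F(z)$ for all dyadic $Q$. Let $Q_k(U)$ be the dyadic cube of side $2^{-k}$ containing $U$. By \eqref{sum}, for almost all such $z$,
\[
\int\sum_k\big(2^{k\sigma}\lambda_z(Q_k(U))\big)^{p-1}\,d\lambda_zU<\infty.
\]
Hence, for $\lambda_z$ almost all $U$, we have $\lambda_z(Q_k(U))\le2^{-k\sigma}$ for all large $k$. By the mass distribution principle, the level set has dimension at least $\sigma$.

Letting $\sigma\uparrow s+t-n$, we get $\dim A\cap(g(B)+z)\ge s+t-n$ for $P_{g\sharp}\lambda$ almost all $z$. With $z=x-g(y)$ this is \eqref{i1}. Since $P_{g\sharp}\lambda$ is non-zero and absolutely continuous, \eqref{i2} follows too.
\end{proof}

\section{Some comments}

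Borel sets contain subsets of positive and finite measure in every smaller dimension. So Theorem \ref{inter} shows that $\mathcal L^n(A-g(B))>0$ for almost all $g$ whenever $A,B$ are Borel sets with $\dim A+\dim B>n$. For $n=2$, Theorem \ref{proj} also gives a positive volume version of the Wang--Zahl theorem. A compact family of lines in $\R^3$ has a union of positive volume if it carries a measure giving mass at most $a^{1+\gamma}R$ to every $a\times R\times1$ plank, $a\le R$.

Condition \eqref{wolff} cannot be replaced by a Frostman condition with exponent greater than $n$. Take the graph of an $h$ with $\det h=(-1)^{n-1}$, and add to it a transversal Cantor set of dimension less than one. All projections $P_g$, $g\in SO(n)$, of this set have dimension less than $n$.

The argument gives no explicit values for $p$ or $\e$. In particular, we do not prove the sharp bound for the exceptional set conjectured in \cite{M24}, which is $N-(s+t-n)$ for $n\ge3$. When $s+(n-1)t/n>n$, an explicit bound is given in \cite[Theorem 4.1]{M24}.

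The $L^2$ approach to intersections is closely tied to Falconer's distance problem, for which a solution was recently given in \cite{OAI}. That work is not used here.

\end{document}
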